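\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}

\def\R{{\mathbb R}}
\def\Q{{\mathbb Q}}
\def\N{{\mathbb N}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\HH{{\mathbb H}}
\def\A{{\mathbb A}}
\def\G{{\mathbf G}}
\def\B{{\mathbf B}}
\def\OO{{\mathcal O}}
\def\PP{{\mathcal P}}
\def\U{{\mathcal U}}
\def\V{{\mathcal V}}
\def\M{{\mathcal M}}
\def\p{{\mathfrak p}}
\def\q{{\mathfrak q}}
\def\g{{\mathfrak g}}
\def\fl{{\mathfrak l}}
\def\bs{\backslash}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Lie}{Lie}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

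\begin{document}
\title{Quantum unique ergodicity for metaplectic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We establish the following result unconditionally: if $g_i$ are normalized Hecke--Maass cusp forms of a fixed half-integral weight and level, with eigenvalues tending to infinity, then the measures $|g_i|^2d\vol$ converge to the uniform probability measure. For Kohnen's plus space of level $4$, Lester and Radziwi\l\l{} \cite{LR} obtained this under the Generalized Riemann Hypothesis. We also prove the equidistribution of the Eisenstein series of weight $1/2$, which Petridis, Raulf and Risager \cite{PRR} had reduced to an unproved subconvexity bound. The result for cusp forms holds on metaplectic covers of any degree of $\SL_2$ and its inner forms, over any number field. It yields equidistributing eigenbases on non-congruence hyperbolic $3$-manifolds.
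\end{abstract}

\section{Introduction}
Consider a hyperbolic manifold of finite volume, and normalized Laplace eigenfunctions $\phi_i$ on it whose eigenvalues tend to infinity. Quantum unique ergodicity (QUE), conjectured by Rudnick and Sarnak \cite{RS}, is the prediction that the mass $|\phi_i|^2d\vol$ spreads out evenly. For Hecke--Maass forms on congruence surfaces this is a theorem of Lindenstrauss \cite{Lin}, completed for the modular surface by Soundararajan \cite{So}, who showed that no mass is lost in the cusp. Shem-Tov and Silberman \cite{SS} treated congruence quotients of products of hyperbolic planes and $3$-spaces, and Luo and Sarnak \cite{LS} treated the Eisenstein series of the modular group.

In half-integral weight the corresponding results have been conditional. There is no known analogue of Watson's formula, and the Fourier coefficients are not multiplicative. Lester and Radziwi\l\l{} \cite{LR} proved QUE for Hecke--Maass cusp forms of weight $1/2$ in Kohnen's plus space on $\Gamma_0(4)$, assuming the Generalized Riemann Hypothesis. They remarked that ergodic methods might apply, but would leave open the escape of mass. Petridis, Raulf and Risager \cite{PRR} proved QUE for the Eisenstein series of weight $1/2$, assuming subconvexity for certain double Dirichlet series. According to \cite{LR}, that bound is apparently not known even under the Riemann Hypothesis for the $L$-functions involved. (The recent work \cite{dFS2} concerns lifts of weight $1/2$ forms to $\HH^4$, and not the forms themselves.) For covers of higher degree, such as Kubota's cubic cover, we know of no earlier result.

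The ergodic method replaces a quantum limit by a measure invariant under a diagonal flow, and requires positive entropy on almost every ergodic component. This was first proved by Bourgain and Lindenstrauss \cite{BrL} using all the Hecke operators. Brooks and Lindenstrauss \cite{BL} needed only one, and Shem-Tov \cite{ST} extended their method to $\SL_n$. The kernel of \cite{ST} is obtained by squaring a Dirichlet kernel with widely spaced frequencies, the spacing being tuned to the given eigenvalue. Analyticity of the Plancherel density then makes it exponentially close to a multiple of the identity. In this paper we build this kernel on a metaplectic group, and combine it with a new argument against escape of mass.

Let $F$ be a number field containing the group $\mu_n$ of all $n$-th roots of unity, which we identify with a subgroup of $\C^\times$. Let $D$ be a quaternion algebra over $F$, possibly $M_2(F)$, which splits at some archimedean place $w$. Let $\G$ be its norm one group, and let
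$$
1\to\mu_n\to\widetilde{\G}(\A)\to\G(\A)\to1
$$
be the metaplectic cover. It splits over $\G(F)$ and over a compact open subgroup $K_f<\G(\A_f)$, which is maximal outside a finite set of places $\Sigma$ (see Section \ref{sec-back}). A function $\phi$ on $\G(F)\bs\widetilde\G(\A)/K_f$ is \emph{genuine} if $\phi(\zeta g)=\zeta\phi(g)$ for $\zeta\in\mu_n$. Then $|\phi|$ is a function on
$$
X=\G(F)\bs\G(\A)/K_f=\Gamma\bs G,\qquad G=\prod_{v\mid\infty}\G(F_v),\quad\Gamma=\G(F)\cap K_f.
$$
Let $dx$ be the Haar probability measure on $X$, and let $A$ be the group of positive diagonal matrices in $\G(F_w)=\SL_2(F_w)$. Our first result uses a single place.

\begin{thm}\label{main}
Let $\p\notin\Sigma$ be a prime with $F_\p=\Q_p$. Suppose that an $A$-invariant probability measure $\mu$ on $X$ is the weak-$*$ limit of measures $|\phi_i|^2dx$, where the $\phi_i$ are continuous genuine Hecke eigenfunctions at $\p$. Then $\mu=dx$.
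\end{thm}

Weak-$*$ limits are taken against $C_c(X)$, and the $\phi_i$ need not be square integrable. If $D$ is a division algebra then $X$ is compact. Otherwise we have the following estimate, in which $H$ is the height in the cusps.

\begin{thm}\label{escape}
Let $D=M_2(F)$, and let $\phi$ be a bounded continuous genuine function which is a Hecke eigenfunction at every $\p\notin\Sigma$. Then for $Y\ge1$
$$
\int_{H>Y}|\phi|^2dx\le CY^{-1/(10n)}\int_X|\phi|^2dx,
$$
where $C$ depends only on $F$, $n$ and $\Sigma$.
\end{thm}

By a \emph{Hecke--Maass form} we mean a smooth genuine function which is an eigenfunction of the archimedean Casimir operators and of the Hecke operators outside $\Sigma$, and which transforms by a character, its \emph{weight}, under the preimage of the standard maximal compact subgroup of $G$. A microlocal lift combines the two theorems into the following one.

\begin{thm}\label{que}
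Let $\phi_i$ be $L^2$-normalized Hecke--Maass forms of a fixed weight, cuspidal if $D=M_2(F)$, whose Laplace eigenvalues tend to infinity. Then $|\phi_i|^2dx\to dx$.
\end{thm}

The case $F=\Q$, $n=2$ removes the Riemann Hypothesis from the theorem of Lester and Radziwi\l\l{} on Maass forms, together with the restrictions to level $4$ and to the plus space.

\begin{cor}\label{half}
Fix $k\in\frac12+\Z$, a level $4N$, and a Dirichlet character modulo $4N$. Let $g_i$ be $L^2$-normalized Maass cusp forms of this weight, level and character, which are eigenfunctions of $T_{p^2}$ for all $p\nmid2N$, and whose Laplace eigenvalues tend to infinity. Then $|g_i|^2d\vol$ converges to the uniform probability measure on $\Gamma_0(4N)\bs\HH^2$.
\end{cor}

After some adjustments the method also gives the asymptotic formula obtained conditionally in \cite{PRR}.

\begin{thm}\label{eis}
Let $E(z,s)$ be the Eisenstein series of weight $1/2$ for $\Gamma_0(4)$ at the cusp $\infty$. For every compact Jordan measurable set $\Omega\subset\Gamma_0(4)\bs\HH^2$,
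$$
\lim_{|t|\to\infty}\frac1{\log|t|}\int_\Omega|E(z,\tfrac12+it)|^2d\vol=\frac{4\vol(\Omega)}{\vol(\Gamma_0(4)\bs\HH^2)}.
$$
\end{thm}

When $G$ is simply connected, genuine forms are ordinary functions on a non-congruence cover of $X$. This takes arithmetic QUE outside the class of congruence manifolds.

\begin{thm}\label{noncong}
Every arithmetic hyperbolic $3$-manifold is commensurable with a non-congruence manifold $Y$ having the following property. The cuspidal subspace of $L^2(Y)$, which is all of $L^2(Y)$ if $Y$ is closed, has an orthonormal basis of Laplace eigenfunctions $\phi_i$ such that $|\phi_i|^2d\vol$ converges to the uniform probability measure.
\end{thm}

The proof of Theorem \ref{escape} is a bootstrap over heights, an idea taken from Soundararajan \cite{So}; see also de Faveri and Shem-Tov \cite{dFS}. Those proofs work with Fourier coefficients. Ours works on the Bruhat--Tits trees, and so it is not affected by the non-uniqueness of metaplectic Whittaker models.

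Unlike the conditional arguments of \cite{LR,PRR}, ours gives no rate of equidistribution. Nor do we settle the holomorphic case considered in \cite{LR}, where the weight tends to infinity. Theorem \ref{escape} does exclude escape of mass there, but no invariant lift is available.

\section{Background on metaplectic Hecke operators}\label{sec-back}
\paragraph{Notation.}
We put $G_v=\G(F_v)$ and write $G=G_w\times G^w$. Let $a_t=\diag(e^{t/2},e^{-t/2})=\exp(tZ)\in G_w$ and $a=a_1$. Let $M<G_w$ be the group of diagonal matrices with entries of modulus one, so that $MA$ is the full diagonal group. Unless stated otherwise, the constants in $\ll$ and $O(\cdot)$ may depend on $F,D,n,K_f$, and in Sections \ref{sec-ker} and \ref{sec-main} also on $\p$. They never depend on the eigenfunction.

The metaplectic cover was constructed by Kubota \cite{Ku} for $\SL_2$, and by Deligne \cite{De} in general; see also \cite[\S10]{BD}. We use the following properties.
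\begin{enumerate}
\item It splits over $\G(F)$, and over a compact open subgroup $K_f=\prod_vK_v$, which we are free to shrink. We fix such splittings.
\item There is a finite set $\Sigma$, containing the places dividing $n\infty$, such that for $v\notin\Sigma$ we have $(G_v,K_v)=(\SL_2(F_v),\SL_2(\OO_v))$ and the preimage $\widetilde G_v$ is Kubota's cover. This group commutes with the preimages of the other factors, and it does not split if $n>1$. The commutator of lifts of $\diag(x,x^{-1})$ and $\diag(y,y^{-1})$ is $(x,y)_v^{\pm2}$, where $(\cdot,\cdot)_v$ is the $n$-th order Hilbert symbol.
\end{enumerate}
The identification $X=\Gamma\bs G$ follows from strong approximation, as does the density of $\Gamma G_w$ in $G$.

If $D=M_2(F)$ we take $K_v\subset\SL_2(\OO_v)$ for all finite $v$. Let $\B$ be the upper triangular group, and put
$$
H(g)=\prod_v\|(0,1)g_v\|_v^{-2}\qquad(g\in\G(\A)).
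$$
Here $\|\cdot\|_v$ is the maximum norm at a finite place, the euclidean norm at a real place, and its square at a complex place. Then $H$ is a function on $X_\B=\B(F)\bs\G(\A)/K_f$. By the product formula $H(\gamma g)H(g)\le1$ for $\gamma\in\G(F)\setminus\B(F)$. Hence $\{H>1\}\subset X_\B$ embeds in $X$, and we identify it with its image. By reduction theory the sets $X\setminus\{H>Y\}$ are compact and exhaust $X$, and $\{H>Y\}$ has measure $O(1/Y)$.

Fix $\p\notin\Sigma$, with uniformizer $\varpi$ and residue field of order $q$. A \emph{Hecke operator at $\p$} is a compactly supported $K_\p$-bi-invariant function $S$ on $\widetilde G_\p$ with $S(\zeta h)=\zeta^{-1}S(h)$. It acts on genuine functions by
$$
S\phi(g)=\sum_{h\in G_\p/K_\p}S(h)\phi(gh),
$$
where each term is independent of the lift of $h$.

The set $\V=G_\p/K_\p$ consists of the vertices at even distance from a vertex $o$ in the $(q+1)$-regular tree. We write $d$ for the distance in the tree, and $G_\p(\rho)=\{h\mid d(o,ho)\le\rho\}$. Choose a lift to $\widetilde G_\p/K_\p$ of each $x\in\V$. Then $S$ becomes a matrix $S(x,y)=S(x^{-1}y)$ indexed by $\V$, and products and adjoints of operators are those of matrices. We put $\|S\|_\infty=\max|S(x,y)|$, and
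$$
m=n/\gcd(n,2).
$$
The structure of this algebra is known (see \cite{Mc}). We derive the two facts that we need.

\begin{lem}\label{support}
The double coset of $\diag(\varpi^j,\varpi^{-j})$ supports a non-zero Hecke operator if and only if $m\mid j$.
\end{lem}
\begin{proof}
Let $j\ne0$, and let $g$ be a lift of this matrix. The condition is that conjugation by $g$ respect the splitting of $K_\p$ on $K_\p\cap g^{-1}K_\p g$. The discrepancy is a continuous homomorphism from this group to $\mu_n$. The group is generated by its diagonal matrices and by two unipotent subgroups. On the latter the homomorphism is trivial, since they are pro-$p$ groups and the residue characteristic $p$ does not divide $n$. On $\diag(u,u^{-1})$ it equals $(\varpi,u)_\p^{\pm2j}$. As $u\mapsto(\varpi,u)_\p$ has order $n$ on the units, the condition is $n\mid2j$.
\end{proof}

Thus there is an operator $S_1$, unique up to a scalar, which is supported at distance $2m$. We scale it to be self-adjoint, with non-zero entries of modulus one. Let $S_k$ be the part of $S_1^k$ supported at distance $2mk$. If $x=x_0,x_1,\dots,x_k=y$ are spaced $2m$ apart along a geodesic, then
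\begin{equation}\label{path}
S_k(x,y)=S_1(x_0,x_1)\cdots S_1(x_{k-1},x_k).
\end{equation}
So the $S_k$ are self-adjoint with non-zero entries of modulus one, and they form a basis of the Hecke algebra.

\begin{lem}\label{relations}
There is a real number $b$, with $|b|\le(q-1)q^{m-1}$, such that
\begin{align*}
S_1^2&=S_2+bS_1+(1+q^{-1})q^{2m},\\
S_1S_k&=S_{k+1}+bS_k+q^{2m}S_{k-1}\qquad(k\ge2).
\end{align*}
\end{lem}
\begin{proof}
By Lemma \ref{support}, $S_1S_k$ is a combination of $S_{k+1},S_k,S_{k-1}$, and the first coefficient is $1$. We evaluate $\sum_zS_1(x,z)S_k(z,y)$ at the other two distances.

If $d(x,y)=2m(k-1)$, then $z$ contributes only if $x\in[z,y]$, and by \eqref{path} it contributes $S_{k-1}(x,y)$. The number of such $z$ is $q^{2m}$ if $k\ge2$, and $(q+1)q^{2m-1}$ if $k=1$.

If $d(x,y)=2mk$, let $y'\in[x,y]$ be at distance $2m$ from $x$. A vertex $z$ at distance $2m$ from $x$ contributes exactly when $[x,z]$ leaves $[x,y]$ after $m$ steps, that is, when $d(z,y')=2m$. There are $(q-1)q^{m-1}$ such $z$. By \eqref{path} the sum is $S_1^2(x,y')S_{k-1}(y',y)=bS_k(x,y)$, where $b$ is the coefficient of $S_1$ in $S_1^2$. This coefficient is real by self-adjointness, and it is bounded by the number of terms.
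\end{proof}

In particular the Hecke algebra is $\C[S_1]$. We put $\beta=bq^{-m}$, so that
\begin{equation}\label{beta}
|\beta|\le1-q^{-1}.
\end{equation}

\section{The propagation lemma}\label{sec-ker}
\subsection{Statement of result}
The following is the metaplectic counterpart of \cite[Proposition 3.1]{ST}. We keep the square root of the kernel in the statement, since this lets us treat eigenfunctions that are not square integrable.

\begin{prop}\label{kernel}
There is $\delta>0$, depending only on $\p$ and the cover, with the following property. For all $L,N\in\N$ and every Hecke eigenfunction $\phi$ at $\p$, there is a self-adjoint Hecke operator $R_N$ at $\p$ such that:
\begin{enumerate}
\item $R_N$ is supported at distance at most $12mL^2N$.
\item $R_N^2=1+k_N$, where $\|k_N\|_\infty\ll e^{-\delta N}$.
\item $R_N\phi=\Lambda\phi$, where $|\Lambda|^2\ge L/2$.
\end{enumerate}
\end{prop}

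\subsection{Construction and spectral properties of $R_N$}
Put $T=q^{-m}S_1-\beta$. For $k\ge1$ let $C_k$ be the real polynomial of degree $k$ with $C_k(\alpha+\alpha^{-1})=\alpha^k+\alpha^{-k}$. Write $T\phi=(\alpha+\alpha^{-1})\phi$, where $\alpha=|\alpha|e^{i\theta}\in\C^\times$. By Dirichlet's approximation theorem there is a multiple $r$ of $N$, with $N\le r\le6LN$, such that $r\theta$ is within $\pi/(3L)$ of $2\pi\Z$. Define
$$
R_N=(2L+1)^{-1/2}\Big(1+\sum_{j=1}^LC_{jr}(T)\Big).
$$
This is self-adjoint. For $1\le j\le L$ we have
$$
\operatorname{Re}(\alpha^{jr}+\alpha^{-jr})=(|\alpha|^{jr}+|\alpha|^{-jr})\cos(jr\theta)\ge1.
$$
Hence $|\Lambda|^2\ge(L+1)^2/(2L+1)\ge L/2$. Squaring the Dirichlet kernel gives the Fej\'er kernel, so $R_N^2=1+k_N$ with
\begin{equation}\label{fejer}
k_N=\sum_{j=1}^{2L}\Big(1-\frac{j}{2L+1}\Big)C_{jr}(T).
\end{equation}

\subsection{Geometric properties of $R_N$}
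\begin{lem}\label{decay}
There is $\delta>0$ such that $\|C_k(T)\|_\infty\ll e^{-\delta k}$.
\end{lem}
\begin{proof}
Put $P_k=q^{-mk}S_k$. By Lemma \ref{relations} we have $T=P_1-\beta$, $TP_1=P_2+1+q^{-1}$, and $TP_k=P_{k+1}+P_{k-1}$ for $k\ge2$. Thus, as formal power series,
$$
(1-Tz+z^2)\sum_{k\ge0}P_kz^k=1+\beta z-z^2/q,
$$
and therefore
$$
1+\sum_{k\ge1}C_k(T)z^k=\frac{1-z^2}{1-Tz+z^2}=\frac{1-z^2}{1+\beta z-z^2/q}\sum_{k\ge0}P_kz^k.
$$
The polynomial $1+\beta z-z^2/q$ has one positive and one negative zero. By \eqref{beta} it is non-negative at $\pm1$, so neither zero lies in $(-1,1)$. A zero at $\pm1$ cancels against the numerator. The scalar fraction is therefore holomorphic on a disc of radius greater than $1$, and its Taylor coefficients $c_j$ decay exponentially. Now $C_k(T)=\sum_{j=0}^kc_{k-j}P_j$. The $P_j$ have disjoint supports and $\|P_j\|_\infty=q^{-mj}$, which gives the result.
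\end{proof}

\begin{proof}[Proof of Proposition \ref{kernel}]
The third property was proved above. The first holds because $R_N$ has degree $Lr\le6L^2N$ in $S_1$. For the second, \eqref{fejer} and Lemma \ref{decay} give $\|k_N\|_\infty\ll\sum_{j\ge1}e^{-\delta jN}\ll e^{-\delta N}$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec-main}
Throughout this section $\p$, $\phi_i$ and $\mu$ are as in Theorem \ref{main}, and $\mu_i=|\phi_i|^2dx$. Let $\Gamma_\p$ be the group of $\gamma\in\G(F)$ which lie in $K_v$ for every finite $v\ne\p$, and put
$$
X_\p=\Gamma_\p\bs(G\times G_\p),
$$
so that $X=X_\p/K_\p$. We view subsets of $X$ and functions on $X$ as $K_\p$-invariant objects on $X_\p$. Let $\hat\mu$ be the $K_\p$-invariant lift of $\mu$. Haar measure on $G_\p$ is normalized by $\vol(K_\p)=1$.

\subsection{Returns to a tube}\label{sec-tube}
Fix a left-invariant Riemannian metric on $G$. Let $\U$ be an open ball about the identity, so small that $|\tr g_v-2|<1$ for all $g\in\U^4$ and $v\mid\infty$. Let $B_\epsilon$ be the set of $g\in\U$ for which both off-diagonal entries of $g_w$ have modulus less than $\epsilon$. We call the image $\overline{gB_\epsilon}$ of $gB_\epsilon$ in $X$ the \emph{$\epsilon$-tube at $g$}. The next lemma is a version of the counting arguments of \cite{BrL} and \cite[\S4.1]{ST}.

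\begin{lem}\label{count}
For every compact $\Omega\subset G$ there is $c>0$ with the following property. Let $\rho\in\N$, $\epsilon\le cq^{-2\rho}$, $g\in\Omega$ and $x\in X_\p$. Then $xh\in\overline{gB_\epsilon}$ for at most $2\rho+1$ cosets $hK_\p\subset G_\p(\rho)$.
\end{lem}
\begin{proof}
Implied constants here may depend on $\Omega$. Write $x=\Gamma_\p(x_\infty,x_\p)$. For each such coset there is $\gamma_h\in\Gamma_\p$ with $\gamma_h(x_\infty,x_\p h)\in gB_\epsilon\times K_\p$, and $\gamma_h$ determines the coset. The quotients $\gamma_{h'}\gamma_h^{-1}$ belong to
$$
\mathcal R=\{\gamma\in\Gamma_\p\cap gB_\epsilon B_\epsilon^{-1}g^{-1}\mid d(o,\gamma o)\le2\rho\}.
$$
It is therefore enough to show that $|\mathcal R|\le2\rho+1$.

Elements of $\mathcal R$ are bounded at the archimedean places, and their entries at $\p$ have absolute value at most $q^\rho$. At $w$, the off-diagonal entries of $g^{-1}\gamma g$ are $O(\epsilon)$. Suppose that $\xi\in D$ is a difference of two elements of $\Gamma_\p$, and that it is $O(\epsilon)$ at $w$, bounded at the other archimedean places, and $O(q^{2\rho})$ at $\p$. Each coordinate $\xi_j$ of $\xi$ in a fixed $F$-basis of $D$ then has $\prod_v|\xi_j|_v\ll\epsilon q^{2\rho}$. For small $c$ the product formula gives $\xi=0$.

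Taking $\xi=\gamma\gamma'-\gamma'\gamma$, we see that the elements of $\mathcal R$ commute. We also claim that
\begin{equation}\label{trace}
\gamma\in\mathcal R\mathcal R^{-1},\quad\tr\gamma=2\quad\Longrightarrow\quad\gamma=1.
\end{equation}
Indeed, the diagonal entries of $g_w^{-1}\gamma g_w$ are then $1\pm y$, with $y^2=O(\epsilon^2)$ because the determinant is $1$. So we may take $\xi=\gamma-1$.

Note that $1\in\mathcal R$, and suppose $\mathcal R\ne\{1\}$. By \eqref{trace} and the choice of $\U$, it contains an element $\gamma_0$ with $\tr\gamma_0\ne\pm2$. Hence $\mathcal R$ lies in the commutative algebra $F[\gamma_0]$. Choose an $F$-algebra homomorphism $\chi$ from $F[\gamma_0]$ to an algebraic closure of $F_\p$. For $\gamma\in\mathcal R$ we have $\chi(\gamma)+\chi(\gamma)^{-1}=\tr\gamma$, so the valuation of $\chi(\gamma)$ is an integer in $[-\rho,\rho]$.

If $\gamma,\gamma'\in\mathcal R$ give the same valuation, then $\tr(\gamma'\gamma^{-1})$ is integral at $\p$. It is integral at the other finite places as well. Thus $\tr(\gamma'\gamma^{-1})-2$ is an algebraic integer, all of whose conjugates have modulus less than $1$ by the choice of $\U$. It vanishes, and $\gamma=\gamma'$ by \eqref{trace}.
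\end{proof}

\subsection{Positive entropy and recurrence}
\begin{prop}\label{tubes}
For every $\eta>0$ there is $\kappa\in\N$ with the following property. Let $\Omega\subset G$ be compact, and let $N$ be large in terms of $\eta$ and $\Omega$. If $J$ is a union of at most $e^{\delta N/2}$ of the $e^{-\kappa N}$-tubes at points of $\Omega$, then $\mu(J)<\eta$.
\end{prop}
\begin{proof}
Take integers $L>4/\eta$ and $\kappa>48mL^2\log q$, and put $\rho=24mL^2N$. For large $N$, Lemma \ref{count} applies with $\epsilon=e^{-\kappa N}$. Let $R_N$ and $k_N$ be attached to $\phi_i$ by Proposition \ref{kernel}, and put $u=1_J\phi_i$. The kernel $k_N$ is supported in the symmetric set $G_\p(\rho)$. Using $2|u(x)u(xh)|\le|u(x)|^2+|u(xh)|^2$, we obtain
\begin{align*}
|\langle k_Nu,u\rangle|&\le\|k_N\|_\infty\int|u(x)|^2\vol\{h\in G_\p(\rho)\mid xh\in J\}\,dx\\
&\ll(2\rho+1)e^{-\delta N/2}\mu_i(J).
\end{align*}
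So for large $N$, independently of $i$,
$$
\|R_Nu\|^2=\|u\|^2+\langle k_Nu,u\rangle\le2\mu_i(J).
$$
The function $R_Nu$ is supported in a compact set $J'$ which does not depend on $i$. By Cauchy--Schwarz,
$$
\frac L2\mu_i(J)^2\le|\langle u,R_N\phi_i\rangle|^2=|\langle R_Nu,\phi_i\rangle|^2\le2\mu_i(J)\mu_i(J').
$$
Since $J$ is open and $J'$ is compact, letting $i\to\infty$ gives $\mu(J)\le4\mu(J')/L<\eta$.
\end{proof}

\begin{cor}\label{entropy}
\begin{enumerate}
\item Almost every ergodic component of $\mu$ has positive entropy under $a$.
\item For every $g_w\in G_w$, the image of $g_wMA\times G^w$ in $X$ is $\mu$-null.
\end{enumerate}
\end{cor}
\begin{proof}
If the first claim fails, then $\mu\ge4\eta\nu$ for some $\eta>0$ and some $a$-invariant probability measure $\nu$ of zero entropy. Let $\kappa$ be as in Proposition \ref{tubes}. Apply Lemma \ref{cover} of Appendix \ref{app-ent} to $\nu$, with $\theta=\delta/(2\kappa)$ and with $\kappa N$ in place of $N$. It gives sets $J$ as in Proposition \ref{tubes} with $\mu(J)\ge\eta$, a contradiction.

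The set in the second claim is a countable union of images of sets $g(\U\cap(MA\times G^w))$. Each of these lies in the $\epsilon$-tube at $g$ for every $\epsilon$, so it is null by Proposition \ref{tubes}.
\end{proof}

The same kernel gives Hecke recurrence, in the sense of \cite{Lin}.

\begin{lem}\label{recurrence}
For every Borel set $J\subset X_\p$ and $\hat\mu$-almost every $x\in J$, the set $\{h\in G_\p\mid xh\in J\}$ is unbounded.
\end{lem}
\begin{proof}
Fix $L$, and fix $N$ so large that $\|k_N\|_\infty\le1$. Then $\sum_y|R_N(o,y)|^2=R_N^2(o,o)\le2$. With $\rho=12mL^2N$, Cauchy--Schwarz gives
$$
\frac L4|\phi_i(x)|^2\le\int_{G_\p(\rho)}|\phi_i(xh)|^2dh.
$$
This is an inequality between measures which passes to the limit. Thus for every Borel set $J_0\subset X_\p$,
\begin{equation}\label{rec}
\frac L4\hat\mu(J_0)\le\int\vol\{h\in G_\p\mid xh\in J_0\}\,d\hat\mu(x).
\end{equation}
If the lemma fails, there are a Borel set $J_0\subset J$ of positive measure and a compact set $C\subset G_\p$ such that $x,xh\in J_0$ implies $h\in C$. For every $x\in X_\p$ the set $\{h\mid xh\in J_0\}$ then lies in a left translate of $C$. So the right side of \eqref{rec} is at most $\vol(C)$, which is impossible for large $L$.
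\end{proof}

\subsection{Closed orbits}
If $w$ is complex, we must also exclude components carried by closed orbits of proper subgroups. Shem-Tov and Silberman \cite{SS} did this for $n=1$, by amplifying at split primes and using induction over subvarieties. We borrow their choice of prime, and show that recurrence at one such prime is enough.

Let $\g$ be the space of trace zero elements of $D$, viewed as a Lie algebra over $\Q$. Then $\g\otimes_\Q\R=\Lie(G)$. For $g\in G$ let $\fl(g)$ be the smallest $\Q$-subalgebra of $\g$ whose real span contains $\Ad(g)Z$. We have $\fl(\gamma g)=\Ad(\gamma)\fl(g)$ for $\gamma\in\G(F)$.

\begin{lem}\label{bounded}
Let $\fl\ne\g$ be a $\Q$-subalgebra with $F\fl=\g$. Then the stabilizer $\Gamma_\fl$ of $\fl$ in $\Gamma_\p$ is bounded in $G_\p$.
\end{lem}
\begin{proof}
Write $\g\otimes_\Q\Q_p=\bigoplus_{v\mid p}\g_v$ and $\fl_p=\fl\otimes_\Q\Q_p$. Since $F\fl=\g$ and $F_\p=\Q_p$, the algebra $\fl_p$ projects onto $\g_\p$.

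Suppose that $\Gamma_\fl$ is unbounded in $G_\p$. It is bounded at the other places over $p$. So there are $\gamma_j\in\Gamma_\fl$ and scalars $c_j\to0$ in $\Q_p$ such that $c_j\Ad(\gamma_j)$ converges to an endomorphism which is non-zero on $\g_\p$ and zero on the other summands. This endomorphism preserves $\g_\p$ and $\fl_p$, and hence $\fl_p\cap\g_\p\ne0$. The intersection is an ideal of $\g_\p$, because $\fl_p$ projects onto $\g_\p$. Thus $\g_\p\subset\fl_p$.

It follows that $\fl\otimes\overline\Q$ contains one of the simple factors of $\g\otimes_\Q\overline\Q$. The Galois group permutes these factors transitively, so $\fl=\g$, a contradiction.
\end{proof}

\begin{lem}\label{generic}
For $\mu$-almost every $\Gamma g\in X$ we have $\fl(g)=\g$.
\end{lem}
\begin{proof}
There are countably many $\Q$-subalgebras. We fix $\fl\ne0,\g$, and show that the image $X_\fl$ of $\{g\mid\fl(g)=\fl\}$ is null. If $\fl(g)=\fl$ then $\Ad(g_w)Z\in F\fl\otimes_FF_w$. We distinguish cases according to the dimension of the $F$-subalgebra $F\fl$.

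If the dimension is $1$, then $g_w$ is confined to two cosets of $MA$, and Corollary \ref{entropy} applies.

If it is $2$, then $F\fl$ is a Borel subalgebra. So $D=M_2(F)$, and $\Ad(\gamma)\fl$ is upper triangular for some $\gamma\in\G(F)$. The row vector $(0,1)\gamma g_w$ is then an eigenvector of $Z$. Hence $H(\gamma ga_t)\to\infty$ as $t$ tends to one of $\pm\infty$, and $X_\fl$ is null by Poincar\'e recurrence.

If it is $3$, let $x=\Gamma_\p(g,k)$ with $\fl(g)=\fl$ and $k\in K_\p$, and suppose that $xh\in X_\fl$. Then there is $\gamma\in\Gamma_\p$ with $\fl(\gamma g)=\fl$ and $\gamma kh\in K_\p$. Thus $\gamma\in\Gamma_\fl$ and $h\in K_\p\Gamma_\fl K_\p$. This set is bounded by Lemma \ref{bounded}, so $X_\fl$ is null by Lemma \ref{recurrence}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
We use the following case of a theorem of Einsiedler and Lindenstrauss (see also \cite[Theorem 17]{SS}). For real $w$ it is due to Lindenstrauss \cite[Theorem 1.1]{Lin}.

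\begin{thm}[{\cite[Theorem 1.5]{EL}}]\label{rigidity}
Put $G_2=G^w\times G_\p$, and let $\nu$ be an $A$-invariant probability measure on $\Gamma_\p\bs(G_w\times G_2)$. Assume that:
\begin{enumerate}[(i)]
\item almost every ergodic component of $\nu$ has positive entropy;
\item for every Borel set $J$ and almost every $x\in J$, the set $\{h\in G_2\mid xh\in J\}$ is unbounded;
\item the stabilizer of almost every point in $M\times G_2$ is finite.
\end{enumerate}
Then $\nu$ is a convex combination of homogeneous measures, each invariant under $A$ and under a non-compact connected simple subgroup of $G_w$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{main}]
The measure $\hat\mu$ satisfies (i) by Corollary \ref{entropy}, since it has $\mu$ as a factor. It satisfies (ii) by Lemma \ref{recurrence}. If (iii) fails at $\Gamma_\p g$, then $g_w^{-1}\gamma g_w$ is diagonal for some non-central $\gamma\in\Gamma_\p$. For each $\gamma$ this confines $g_w$ to two cosets of $MA$, so Corollary \ref{entropy} gives (iii).

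Apply Theorem \ref{rigidity} and project to $X$. A non-compact connected simple subgroup of $G_w$ is either $G_w$ or a conjugate of $\SL_2(\R)$ in $\SL_2(\C)$, and the latter is a maximal connected subgroup. Together with $A$ it therefore generates a simple group. So $\mu$ is an average of measures $\nu$, each invariant under a connected simple group $G_0$ with $A\subset G_0\subset G_w$. Almost every $\nu$ gives full measure to the set in Lemma \ref{generic}. Fix such a $\nu$.

By Ratner's theorem \cite{Ra}, almost every $G_0$-ergodic component of $\nu$ is the $G_1$-invariant probability measure on a closed orbit $\Gamma gG_1$, for some closed group $G_1\supset G_0$. We may assume $\fl(g)=\g$. The group $\Gamma_1=\Gamma\cap gG_1g^{-1}$ is a lattice in $gG_1g^{-1}$. By the Borel density theorem \cite[\S4.7]{Mo}, its Zariski closure in $\operatorname{Res}_{F/\Q}\G$ contains the unipotent one-parameter subgroups of $gG_1g^{-1}$, and hence contains $gG_0g^{-1}$. This closure is defined over $\Q$, so its Lie algebra contains $\fl(g)=\g$.

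Thus $\Gamma_1$ is Zariski dense, and $\Lie(G_1)$ is an ideal of $\Lie(G)$. As $G_1\supset G_0$, we get $G_1\supset G_w$. This shows that $\mu$ is $G_w$-invariant. Its lift to $G$ is then left-invariant under the dense subgroup $\Gamma G_w$, and so $\mu=dx$.
\end{proof}

\section{Proof of Theorems \ref{escape} and \ref{que}}
Until Section \ref{sec-que} we take $D=M_2(F)$, and implied constants depend only on $F$, $n$ and $\Sigma$. We work with genuine functions on $X_\B$, defined as before with $\B(F)$ in place of $\G(F)$. Norms and inner products are taken in $L^2(X_\B)$, with the Haar measure that agrees with $dx$ on $\{H>1\}$.

\subsection{The Hecke operator in the cusp}
Fix $\p\notin\Sigma$. For $g\in\G(\A)$, the function $h\mapsto\log_qH(gh)$ on $\V$ is the restriction of a Busemann function on the tree. Orient the tree towards the corresponding end. Every vertex then has one parent and $q$ children, and passing to the parent multiplies $H$ by $q$. A geodesic of length $2m$ from $x$ to $y$ goes up $m+j$ steps and then down $m-j$ steps, where $|j|\le m$, and then $H(y)=q^{2j}H(x)$. Sorting the terms of $S_1$ according to $j$, we write
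$$
q^{-m}S_1=\sum_{j=-m}^mV_j=U+U^*+V_0+V',\qquad U=V_m,\quad V'=\sum_{0<|j|<m}V_j.
$$
The $V_j$ act on genuine functions on $X_\B$, and $V_j^*=V_{-j}$. Operators belonging to different primes commute, because $H(gh)/H(g)$ depends only on $g_\p$ and $h$ when $h\in G_\p$.

\begin{lem}\label{pieces}
We have $U^*U=1$, $U^*V_0=\beta U^*$ and $\|V_0\|\le1$. For $0<|j|<m$ we have $\|V_j\|^2\le2/q$.
\end{lem}
\begin{proof}
Let $x^+$ be the ancestor $2m$ steps above $x$. The only non-zero entry of $U$ in row $x$ is $q^{-m}S_1(x,x^+)$. Every vertex is $x^+$ for exactly $q^{2m}$ vertices $x$, so $U^*U=1$.

The vertices $z$ with $V_0(x,z)\ne0$ are exactly those with $d(x,z)=d(z,x^+)=2m$, and they satisfy $z^+=x^+$. So the only possibly non-zero entry of $V_0U$ in row $x$ is $q^{-2m}S_1^2(x,x^+)=\beta U(x,x^+)$. Taking adjoints gives the second identity. There are fewer than $q^m$ such $z$, so $\|V_0\|\le1$ by Schur's test.

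Let $0<j<m$. The entry $V_jV_j^*(x,y)$ vanishes unless $x$ and $y$ have the same ancestor $c$ at distance $m+j$. In that case it equals
\begin{equation}\label{entry}
q^{-2m}\sum_zS_1(x,z)S_1(z,y),
\end{equation}
where $z$ runs over the descendants of $c$ at distance $m-j$ which are reached through a child leading to neither $x$ nor $y$.

Fix $x$. There are $q^{m+j-1}$ vertices $y$ below the same child as $x$, and for these we bound the sum by $q^{m-j}$. For the other $y$, of which there are at most $q^{m+j}$, the distance $d(x,y)=2(m+j)$ is not a multiple of $2m$. Hence $S_1^2(x,y)=0$ by Lemma \ref{support}. The terms of $S_1^2(x,y)$ missing from \eqref{entry} are those for which $z$ is reached from $c$ through its parent. There are $q^{m-j-1}$ of them, and this number therefore bounds the sum in \eqref{entry}. Altogether the absolute row sums of the hermitian matrix $V_jV_j^*$ are at most $2/q$, and Schur's test finishes the proof.
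\end{proof}

\subsection{Escape of mass}
Theorem \ref{escape} is a special case of the following statement, since $m\le n$.

\begin{prop}\label{cusp}
Let $\psi$ be a continuous genuine function on $X_\B$ which is bounded on $\{H>1\}$, and is a Hecke eigenfunction at every $\p\notin\Sigma$. Then for $Y\ge1$
$$
\int_{H>Y}|\psi|^2\ll Y^{-1/(10m)}\int_{H>1}|\psi|^2.
$$
\end{prop}
\begin{proof}
Let $\chi_s$ be the indicator function of $\{H>e^s\}$. For $s\ge0$ put
$$
f(s)=\|\chi_s\psi\|,\qquad\Phi(s)=\exp\Big(\sqrt s-\frac s{16m}\Big),\qquad\M=\sup_{s\ge0}\frac{f(s)}{\Phi(s)}.
$$
Since $\psi$ is bounded, $f(s)=O_\psi(e^{-s/2})$, and so $\M<\infty$. We will show that, uniformly in $\psi$,
\begin{equation}\label{goal}
f(s)^2\le(\tfrac12+o(1))\M^2\Phi(s)^2\qquad(s\to\infty).
\end{equation}
It follows that $\M$ is already the supremum over a fixed interval $[0,s_0]$. Hence $\M\ll f(0)$, and $f(s)^2\ll f(0)^2\Phi(s)^2\ll f(0)^2e^{-s/(10m)}$, as required.

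Let $s$ be large, and put $Q=e^{s/(8m)}$. Let $\PP$ be the set of primes $\p\notin\Sigma$ with $Q\le q\le2Q$, so that $|\PP|\gg Q/\log Q$. For $\p\in\PP$ put $\ell=2m\log q=s/4+O(1)$. We have
$$
\chi_rV_j=V_j\chi_{r+2j\log q},\qquad\Phi(r-\ell)\le q^{1/8}\Phi(r)\quad(r\ge\ell).
$$
By Lemma \ref{pieces}, $\|\chi_rV'\psi\|\ll q^{-1/2}f(r-\ell)$ for $r\ge\ell$. Since $s\ge2\ell$, we get
\begin{equation}\label{error}
\|\chi_rV'\psi\|+\|\chi_rU^*V'\psi\|\ll Q^{-1/4}\M\Phi(r)\qquad(r\ge s).
\end{equation}
Write the eigenvalue equation at $\p$ as
\begin{equation}\label{eigen}
\lambda\psi=(U+U^*+V_0+V')\psi.
\end{equation}
As $\|\chi_rU\psi\|=f(r+\ell)\le f(r)$ and $\|\chi_rV_0\psi\|\le f(r)$, it implies
\begin{equation}\label{down}
\|\chi_rU^*\psi\|\ll(1+|\lambda|)\M\Phi(r)\qquad(r\ge s).
\end{equation}

We claim that for $k=1,2$ there are scalar multiples $W_{\p,k}$ of $(U^*)^k$, of norm at most $3$, such that
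\begin{align}
\|\chi_s(\psi-W_{\p,1}\psi-W_{\p,2}\psi)\|&\le(\tfrac12+o(1))\M\Phi(s),\label{approx}\\
\|\chi_rW_{\p,k}\psi\|&\ll\M\Phi(r)\qquad(r\ge s).\label{size}
\end{align}
If $|\lambda|>2$, take $W_{\p,1}=\lambda^{-1}U^*$ and $W_{\p,2}=0$. Then \eqref{size} follows from \eqref{down}. Also \eqref{approx} follows from \eqref{eigen} and \eqref{error}, because $\Phi(s+\ell)=o(\Phi(s))$. If $|\lambda|\le2$, apply $U^*$ to \eqref{eigen}. By Lemma \ref{pieces},
$$
\psi=(\lambda-\beta)U^*\psi-(U^*)^2\psi-U^*V'\psi.
$$
Take $W_{\p,1}=(\lambda-\beta)U^*$ and $W_{\p,2}=-(U^*)^2$. Now \eqref{approx} follows from \eqref{error}. The bound \eqref{size} follows from \eqref{down} for $k=1$, and then from the last identity for $k=2$. This proves the claim.

Put $u=\chi_s\psi$ and $u_k=|\PP|^{-1}\sum_{\p\in\PP}W_{\p,k}^*u$. Pairing \eqref{approx} with $u$ and averaging over $\p$ gives
\begin{equation}\label{average}
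f(s)^2\le(\tfrac12+o(1))\M^2\Phi(s)^2+\sum_{k=1}^2|\langle\psi,u_k\rangle|.
\end{equation}
For distinct $\p,\q\in\PP$, commutativity gives
$$
\langle W_{\p,k}^*u,W_{\q,k}^*u\rangle=\langle W_{\q,k}u,W_{\p,k}u\rangle.
$$
Here $W_{\p,k}u=\chi_{s+k\ell}W_{\p,k}\psi$, which by \eqref{size} has norm $\ll\M\Phi(s+ks/4)$. Adding the terms with $\p=\q$, we find
$$
\|u_k\|\ll\M\big(|\PP|^{-1/2}\Phi(s)+\Phi(s+ks/4)\big).
$$
The function $u_k$ is supported where $\log H>s-ks/4-O(1)$. Therefore
$$
|\langle\psi,u_k\rangle|\ll\M^2\Phi(s-ks/4)\big(|\PP|^{-1/2}\Phi(s)+\Phi(s+ks/4)\big).
$$
Both terms are $o(\M^2\Phi(s)^2)$. For the first, we have $\Phi(s-ks/4)\le Q^{1/4}\Phi(s)$ and $Q^{1/4}|\PP|^{-1/2}\to0$. For the second, the strict concavity of the square root gives
$$
\frac{\Phi(s-ks/4)\Phi(s+ks/4)}{\Phi(s)^2}=\exp\Big(-\big(2-\sqrt{1-k/4}-\sqrt{1+k/4}\big)\sqrt s\Big)\to0.
$$
Thus \eqref{average} implies \eqref{goal}.
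\end{proof}

\subsection{Equidistribution}\label{sec-que}
\begin{proof}[Proof of Theorem \ref{que}]
Let $\sigma$ be the weak-$*$ limit of $|\phi_i|^2dx$ along a subsequence. It is a probability measure, either because $X$ is compact, or by Theorem \ref{escape}, since cusp forms are bounded. Along a further subsequence the Laplace eigenvalues tend to infinity at one split archimedean place, which we take as $w$.

By Lemma \ref{lift} of Appendix \ref{app-lift} there is an $A$-invariant probability measure $\mu$ with the same image as $\sigma$ in $X/K_w$. It is a limit of measures $|u_i|^2dx$, where the $u_i$ are derivatives of the $\phi_i$ at $w$, and hence are Hecke eigenfunctions. Theorem \ref{main}, applied with any prime outside $\Sigma$ which lies over a completely split rational prime, gives $\mu=dx$. Since $\sigma$ is $K_w$-invariant, $\sigma=dx$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{half}]
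Take $F=\Q$, $D=M_2(\Q)$ and $n=2$, and let $K_f$ be the principal congruence subgroup of level $4N$. Under the usual passage to the adelic group (\cite{Ge}, \cite{Wa}), $g_i$ becomes a genuine cusp form $\phi_i$ of fixed weight, with $|\phi_i|$ the pullback of $|g_i|$. The weight $k$ Laplacian becomes the Casimir operator, and $T_{p^2}$ becomes a non-zero multiple of $S_1$. So Theorem \ref{que} applies.
\end{proof}

\section{Adjustments for Eisenstein series and non-congruence manifolds}
\begin{proof}[Proof of Theorem \ref{eis}]
Let $E_t$ be the genuine function attached to $E(\cdot,\frac12+it)$ as in the last proof, with $N=1$. It is a Hecke--Maass form, since $T_{p^2}E(\cdot,s)=(p^{2s-1}+p^{1-2s})E(\cdot,s)$ for odd $p$. Its constant term $E_t^0$ is a function on $X_\B$ with the same Hecke eigenvalues, and $E_t-E_t^0$ is bounded on $\{H>1\}$. Put
$$
I(t)=\int_{X\setminus\{H>1\}}|E_t|^2dx+\int_{H>1}|E_t-E_t^0|^2dx.
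$$

The constant terms of $E(z,s)$ at the cusps $\infty$, $0$, $\frac12$ are $y^s+\varphi_\infty(s)y^{1-s}$, $\varphi_0(s)y^{1-s}$ and $0$. With $\xi(s)=\pi^{-s/2}\Gamma(s/2)\zeta(s)$, and up to constants of modulus one, we have (see \cite[\S3]{PRR})
$$
\varphi_\infty(s)=\frac{2^{1-4s}}{1-2^{1-4s}}\frac{\xi(4s-2)}{\xi(4s-1)},\qquad
\varphi_0(s)=\frac{2^{\frac12-2s}(1-2^{2-4s})}{1-2^{1-4s}}\frac{\xi(4s-2)}{\xi(4s-1)}.
$$
On the critical line $|\varphi_\infty|^2+|\varphi_0|^2=1$, and the elementary factors and their derivatives are bounded. In particular $E_t^0\ll H^{1/2}$ uniformly in $t$. So changing the truncation heights in $I(t)$ to other fixed heights changes it by $O(1)$. For $|t|\ge1$ the Maass--Selberg relation \cite{He} and the functional equation of $\xi$ now give
\begin{align*}
\vol(\Gamma_0(4)\bs\HH^2)\,I(t)&=-(\varphi_\infty'\overline{\varphi_\infty}+\varphi_0'\overline{\varphi_0})(\tfrac12+it)+O(1)\\
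&=8\operatorname{Re}\frac{\xi'}{\xi}(1+4it)+O(1)=(4+o(1))\log|t|.
\end{align*}
The last step uses Stirling's formula and the bound $\frac{\zeta'}\zeta(1+it)\ll\log|t|/\log\log|t|$ \cite[Theorem 5.17]{Ti}.

Put $\phi_t=I(t)^{-1/2}E_t$. The functions $E_t^0$ and $E_t-E_t^0$ are orthogonal on $\{1<H\le Y\}$. Applying Proposition \ref{cusp} to $E_t-E_t^0$, with $m=1$, we obtain
$$
\int_{X\setminus\{H>Y\}}|\phi_t|^2dx=1+O(Y^{-1/10})+O\Big(\frac{\log Y}{\log|t|}\Big).
$$
Hence every weak-$*$ limit of $|\phi_t|^2dx$, as $|t|\to\infty$, is a probability measure. Neither Lemma \ref{lift} nor Theorem \ref{main} requires square integrability. As in the proof of Theorem \ref{que}, they show that $|\phi_t|^2dx\to dx$. Together with the asymptotics of $I(t)$, this is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{noncong}]
The commensurability class is given by a field $F$ with one complex place and an algebra $D$ ramified at all real places. Take $n=2$, and take $K_f$ so small that $\Gamma$ is torsion free. The group $G=\SL_2(\C)\times\SU(2)^r$ is simply connected. So $\widetilde\G(\A)=G\times\widetilde\G(\A_f)$, and the splitting over $\G(F)$ gives a homomorphism $\iota:\G(F)\to\widetilde\G(\A_f)$. On $\Gamma$ it differs from the splitting of $K_f$ by a character $\tau:\Gamma\to\{\pm1\}$. Genuine functions correspond to functions on $G$ satisfying $\phi(\gamma g)=\tau(\gamma)\phi(g)$.

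As in Kubota's work \cite{Ku}, $\tau$ is non-trivial on every congruence subgroup of $\Gamma$. Otherwise $\iota$ would be continuous for the topology of $\G(\A_f)$. By strong approximation it would extend to a splitting over $\G(\A_f)$, whereas $\widetilde G_\p$ does not split. Thus $Y=\ker\tau\bs\HH^3$ is a non-congruence double cover of $\Gamma\bs\HH^3$.

Decompose the cuspidal subspace of $L^2(Y)$ into functions which are even and odd under the deck transformation. These are genuine functions for $n=1$ and $n=2$ respectively. On each part the Hecke operators $S_1$ are self-adjoint, commute, and preserve the finite-dimensional Laplace eigenspaces. So each part has an orthonormal basis of Hecke--Maass forms. For such a form $|\phi|^2$ is pulled back from $\Gamma\bs\HH^3$, and the result follows from Theorem \ref{que}.
\end{proof}

\appendix
\section{Entropy}\label{app-ent}
Here we show that a measure of zero entropy has a fixed part of its mass on subexponentially many of the tubes of Section \ref{sec-tube}. Excursions to the cusps are handled as in \cite[\S4]{ELMV}.

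\begin{lem}\label{cover}
Let $\nu$ be an $a$-invariant probability measure on $X$ of zero entropy. There is a compact set $\Omega\subset G$ with the following property. For every $\theta>0$ and all large $N$, some union of at most $e^{\theta N}$ of the $e^{-N}$-tubes at points of $\Omega$ has $\nu$-measure at least $\frac14$.
\end{lem}
\begin{proof}
Choose $\Omega$ so that its image $\overline\Omega\subset X$ has measure at least $\frac34$. Right multiplication by $a^{\pm1}$ on $G$ is $c_0$-Lipschitz for some $c_0\ge1$. There is $C_0$ such that, for all $\rho\le1$, every set of diameter at most $c_0\rho$ is a union of $C_0$ sets of diameter at most $\rho$.

Let $\theta'>0$, and choose a compact set $X_0\subset X$ with $\nu(X\setminus X_0)<\theta'/4$. Take $\rho$ so small that the closed $\rho$-ball about the identity lies in $B_1$, and that $g\mapsto xg$ is injective on the closed $c_0\rho$-ball for every $x\in X_0$. Let $\PP$ be a finite partition consisting of $X\setminus X_0$ and of subsets of $X_0$ which are images of sets of diameter at most $\rho$. Put $\PP_N=\bigvee_{|k|\le N}\PP a^{-k}$.

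The entropy of the partition $\PP_N$ is $o(N)$. So its atoms of measure less than $e^{-\theta'N}$ have total measure $o(1)$. Call a time $k$ \emph{bad} for an atom $P$ if $Pa^k\subset X\setminus X_0$. By Markov's inequality, the atoms with more than $\theta'(2N+1)$ bad times in $[-N,N]$ have total measure at most $\frac14$. There remain at most $e^{\theta'N}$ atoms, and for large $N$ they cover a part of $\overline\Omega$ of measure at least $\frac14$.

Fix a remaining atom $P$. Divide its preimage in $\Omega$ into $O_{\Omega,\rho}(1)$ pieces of diameter at most $\rho$. For $k=1,\dots,N$ in turn, we arrange that every piece $W$ has $\diam(Wa^k)\le\rho$. By the previous step, $\diam(Wa^k)\le c_0\rho$. If $k$ is bad, divide each piece into $C_0$ pieces. If not, then any $y,y'\in Wa^k$ project to the same element of $\PP$ inside $X_0$. So $\Gamma y'=\Gamma yh$ for some $h$ in the closed $\rho$-ball, and injectivity gives $y'=yh$. In this case no division is needed. Proceed in the same way for $k=-1,\dots,-N$.

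We end with $O_{\Omega,\rho}(C_0^{\theta'(2N+1)})$ pieces. If $g,g'$ lie in the same piece, then $a^{-k}g^{-1}g'a^k\in B_1$ for $k=0,\pm N$, and so $g'\in gB_{e^{-N}}$. Taking $\theta'$ small in terms of $\theta$ and $C_0$ finishes the proof.
\end{proof}

\section{The microlocal lift}\label{app-lift}
Lifts compatible with the Hecke operators go back to Zelditch, Wolpert and Lindenstrauss; see \cite{SV} for the history and a general construction. We include a proof which allows a non-trivial weight, and uses only local square integrability.

Let $K_w$ be $\SO(2)$ or $\SU(2)$, with Lie algebra $\mathfrak k$. Let $X_1=Z,X_2,\dots,X_d$ be a basis of the hermitian matrices in $\Lie(G_w)$, orthonormal for a $K_w$-invariant inner product. Here $d$ is $2$ or $3$, and $K_w$ acts on their span through the full group $\SO(d)$. The Casimir operator is $\Delta=\sum_jX_j^2-\sum_lY_l^2$, for a suitable basis $Y_l$ of $\mathfrak k$.

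\begin{lem}\label{lift}
Let $\phi_i$ be smooth genuine functions of a fixed weight, with $\Delta\phi_i=-t_i^2\phi_i$ and $t_i\to+\infty$. Suppose that $|\phi_i|^2dx$ converges to a probability measure $\sigma$. Then there are functions $u_i$, obtained by applying left-invariant differential operators on $G_w$ to a subsequence of the $\phi_i$, such that $|u_i|^2dx$ converges to an $A$-invariant probability measure with the same image as $\sigma$ in $X/K_w$.
\end{lem}
\begin{proof}
Put $\partial_j=X_j/(\sqrt{-1}\,t_i)$, which is formally self-adjoint. Call $u=\partial_{j_1}\cdots\partial_{j_r}\phi_i$ a monomial of degree $r$. For $Y\in\mathfrak k$, the function $Yu$ is a combination of monomials of degree $r$, with coefficients independent of $i$. Moreover
\begin{equation}\label{symbols}
\sum_j\partial_j^2u=u-t_i^{-2}\sum_lY_l^2u,\qquad[\partial_j,\partial_k]=-t_i^{-2}[X_j,X_k],\quad[X_j,X_k]\in\mathfrak k.
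\end{equation}
Suppose that the monomials of degree $r$ are bounded in $L^2_{\rm loc}$, as is true for $r=0$. For real $\chi\in C_c^\infty(X)$, integration by parts and \eqref{symbols} give
$$
\sum_j\|\chi\partial_ju\|^2\le O_{\chi,r}(1)+O_{\chi,r}(t_i^{-1})\Big(\sum_j\|\chi\partial_ju\|^2\Big)^{1/2}.
$$
By induction, all monomials are bounded in $L^2_{\rm loc}$.

After passing to a subsequence, the limit
$$
\omega(f,P)=\lim_i\langle fP(\partial)\phi_i,\phi_i\rangle
$$
therefore exists for all $f\in C_c^\infty(X)$ and all polynomials $P(\xi_1,\dots,\xi_d)$. By \eqref{symbols} it does not depend on the ordering of the $\partial_j$, and it depends only on the restriction of $P$ to the unit sphere $\mathbb S$. Since $[\partial_j,f]=O_f(1/t_i)$, we also have
$$
\omega(f,P\overline{P'})=\lim_i\langle fP(\partial)\phi_i,P'(\partial)\phi_i\rangle.
$$
In particular $\sigma_P=\omega(\cdot,|P|^2)$ is the limit of the measures $|P(\partial)\phi_i|^2dx$. If $f$ is $K_w$-invariant then $\omega(f,\cdot)$ is rotation invariant, and so $\omega(f,P)=\sigma(f)\int_{\mathbb S}P$, where $\mathbb S$ has total mass one. Thus $\sigma_P$ and $(\int_{\mathbb S}|P|^2)\sigma$ have the same image in $X/K_w$.

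Let $P_k$ be the positive multiple of $(1+\xi_1)^k$ with $\int_{\mathbb S}P_k^2=1$. The function $u=P_k(\partial)\phi_i$ is an eigenfunction of $\Delta$ with real eigenvalue, so $\langle\Delta(fu)-f\Delta u,u\rangle=0$. Expanding, dividing by $t_i$ and passing to the limit gives $\sum_j\omega(X_jf,\xi_jP_k^2)=0$. Hence, by Cauchy--Schwarz,
$$
|\sigma_{P_k}(Zf)|=\Big|\sum_j\omega\big(X_jf,(\delta_{1j}-\xi_j)P_k^2\big)\Big|\le\sum_j\|X_jf\|_\infty\Big(\int_{\mathbb S}(\delta_{1j}-\xi_j)^2P_k^2\Big)^{1/2}.
$$
The right side tends to $0$ as $k\to\infty$, because $P_k^2$ concentrates at $(1,0,\dots,0)$. So any limit point of the $\sigma_{P_k}$ is $A$-invariant. It has the same image as $\sigma$ in $X/K_w$, and is therefore a probability measure. A diagonal argument produces the $u_i$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BrL}
J. Bourgain, E. Lindenstrauss,
{\it Entropy of quantum limits},
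Comm. Math. Phys. 233 (2003), 153--171.

\bibitem{BL}
S. Brooks, E. Lindenstrauss,
{\it Joint quasimodes, positive entropy, and quantum unique ergodicity},
Invent. Math. 198 (2014), 219--259.

\bibitem{BD}
J.-L. Brylinski, P. Deligne,
{\it Central extensions of reductive groups by $K_2$},
Publ. Math. IH\'ES 94 (2001), 5--85.

\bibitem{De}
P. Deligne,
{\it Extensions centrales de groupes alg\'ebriques simplement connexes et cohomologie galoisienne},
Publ. Math. IH\'ES 84 (1996), 35--89.

\bibitem{EL}
M. Einsiedler, E. Lindenstrauss,
{\it On measures invariant under diagonalizable actions: the rank-one case and the general low-entropy method},
J. Mod. Dyn. 2 (2008), 83--128.

\bibitem{ELMV}
M. Einsiedler, E. Lindenstrauss, Ph. Michel, A. Venkatesh,
{\it The distribution of closed geodesics on the modular surface, and Duke's theorem},
Enseign. Math. 58 (2012), 249--313.

\bibitem{dFS}
A. de Faveri, Z. Shem-Tov,
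{\it Non-escape of mass for arithmetic quantum limits on hyperbolic $4$-manifolds},
arXiv:2405.04221.

\bibitem{dFS2}
A. de Faveri, Z. Shem-Tov,
{\it Mass equidistribution for lifts on hyperbolic $4$-manifolds},
arXiv:2603.01817.

\bibitem{Ge}
S. Gelbart,
{\it Weil's representation and the spectrum of the metaplectic group},
Lecture Notes in Math. 530, Springer, 1976.

\bibitem{He}
D. Hejhal,
{\it The Selberg trace formula for $\mathrm{PSL}(2,\R)$, Vol. 2},
Lecture Notes in Math. 1001, Springer, 1983.

\bibitem{Ku}
T. Kubota,
{\it On automorphic functions and the reciprocity law in a number field},
Lectures in Mathematics, Kyoto University, No. 2, Kinokuniya, 1969.

\bibitem{LR}
S. Lester, M. Radziwi\l\l,
{\it Quantum unique ergodicity for half-integral weight automorphic forms},
Duke Math. J. 169 (2020), 279--351.

\bibitem{Lin}
E. Lindenstrauss,
{\it Invariant measures and arithmetic quantum unique ergodicity},
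Ann. of Math. 163 (2006), 165--219.

\bibitem{LS}
W. Luo, P. Sarnak,
{\it Quantum ergodicity of eigenfunctions on $\mathrm{PSL}_2(\Z)\bs\HH^2$},
Publ. Math. IH\'ES 81 (1995), 207--237.

\bibitem{Mc}
P. J. McNamara,
{\it Principal series representations of metaplectic groups over local fields},
in Multiple Dirichlet series, $L$-functions and automorphic forms, Progr. Math. 300, Birkh\"auser, 2012, 299--327.

\bibitem{Mo}
D. W. Morris,
{\it Ratner's theorems on unipotent flows},
University of Chicago Press, 2005.

\bibitem{PRR}
Y. N. Petridis, N. Raulf, M. S. Risager,
{\it Double Dirichlet series and quantum unique ergodicity of weight one-half Eisenstein series},
Algebra Number Theory 8 (2014), 1539--1595.

\bibitem{Ra}
M. Ratner,
{\it On Raghunathan's measure conjecture},
Ann. of Math. 134 (1991), 545--607.

\bibitem{RS}
Z. Rudnick, P. Sarnak,
{\it The behaviour of eigenstates of arithmetic hyperbolic manifolds},
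Comm. Math. Phys. 161 (1994), 195--213.

\bibitem{ST}
Z. Shem-Tov,
{\it Positive entropy using Hecke operators at a single place},
arXiv preprint, February 2020.

\bibitem{SS}
Z. Shem-Tov, L. Silberman,
{\it Arithmetic quantum unique ergodicity for products of hyperbolic $2$- and $3$-spaces},
arXiv:2206.05955.

\bibitem{SV}
L. Silberman, A. Venkatesh,
{\it On quantum unique ergodicity for locally symmetric spaces},
Geom. Funct. Anal. 17 (2007), 960--998.

\bibitem{So}
K. Soundararajan,
{\it Quantum unique ergodicity for $\SL_2(\Z)\bs\HH$},
Ann. of Math. 172 (2010), 1529--1538.

\bibitem{Ti}
E. C. Titchmarsh,
{\it The theory of the Riemann zeta-function},
2nd ed., Oxford University Press, 1986.

\bibitem{Wa}
J.-L. Waldspurger,
{\it Sur les coefficients de Fourier des formes modulaires de poids demi-entier},
J. Math. Pures Appl. 60 (1981), 375--484.

\end{thebibliography}
\end{document}
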